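\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{question}[prop]{Question}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}

\begin{document}

\title[Density of robust Arnold diffusion]{$C^r$-density of robust Arnold diffusion for a class of a priori chaotic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a symplectic diffeomorphism have a closed normally hyperbolic manifold $A$, of any dimension, with a homoclinic channel. Under a pinching condition we prove that, for an open and dense set of nearby $C^r$ symplectic diffeomorphisms, the scattering maps generate a group acting minimally on $A$, and the homoclinic class of $A$ is transitive. The condition always holds for smooth maps with one hyperbolic degree of freedom and subexponential inner dynamics. We need no twist, no convexity and no small parameter. As applications, we obtain: 1. open and dense transitivity along $A$ near the product of a chaotic surface map with any sufficiently dominated symplectic map; 2. open and dense drift of the actions near the product of a chaotic surface map with an integrable map in any number of degrees of freedom.
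\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

How far an orbit can travel is one of the oldest questions in Hamiltonian dynamics. KAM theory confines most orbits of a nearly integrable system. In high dimension, however, the invariant tori do not separate the phase space, and Arnold \cite{Ar} showed by an example that other orbits may drift over a distance that does not shrink with the perturbation. He expected this behaviour to be typical. In much of the later work, the drift takes place along an invariant manifold of the following kind.

Throughout, $(W,\omega)$ is a closed symplectic manifold, and $\Diff^r(W,\omega)$ is the group of its $C^r$ symplectic diffeomorphisms.

\begin{defi}[Normally hyperbolic manifold]\label{def nh}
Let $F\in\Diff^r(W,\omega)$. A closed connected invariant submanifold $A$ of positive dimension is \emph{normally hyperbolic} if there are a continuous invariant splitting $T_AW=E^s\oplus TA\oplus E^u$ with $E^u\neq0$, a Riemannian metric, continuous functions $\lambda<\mu$ on $A$ and a constant $0<\chi<\min\lambda$ such that, for unit vectors $v$ at $y\in A$,
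\begin{equation}\label{rates}
\begin{aligned}
e^{-\mu(y)}&<\|DF(v)\|<e^{-\lambda(y)} &&\text{if } v\in E^s,\\
e^{-\chi}&<\|DF(v)\|<e^{\chi} &&\text{if } v\in TA,\\
e^{\lambda(y)}&<\|DF(v)\|<e^{\mu(y)} &&\text{if } v\in E^u.
\end{aligned}
\end{equation}
We call $g=F|_A$ the \emph{inner map}.
\end{defi}

The stable and unstable manifolds $W^s(A)$, $W^u(A)$ are foliated by the strong leaves $W^{ss}(y)$, $W^{uu}(y)$, $y\in A$. We write $\pi^s,\pi^u$ for the projections to $A$ along these leaves. A map $F'$ that is $C^1$-close to $F$ has a continuation $A_{F'}$ of $A$.

\begin{defi}[Homoclinic class, channel, scattering map]\label{def channel}
A point $z\in W^s(A)\cap W^u(A)$ outside $A$ is a \emph{transverse homoclinic point} if the strong unstable leaf through $z$ is transverse to $W^s(A)$ at $z$. The closure $\cC(F,A)$ of the set of these points is the \emph{homoclinic class} of $A$.

A \emph{channel} is a closed submanifold $\Gamma$ of both $W^s(A)$ and $W^u(A)$, made of transverse homoclinic points, which $\pi^s$ and $\pi^u$ both map diffeomorphically onto $A$. Its \emph{scattering map} \cite{DLS1} is
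\[
S_\Gamma=\pi^s\circ(\pi^u|_\Gamma)^{-1}\colon A\to A.
\]
\end{defi}

Systems with a channel are called \emph{a priori chaotic}. Their homoclinic class contains $A$. So if $F$ is transitive on $\cC(F,A)$, a single orbit visits any prescribed sequence of open sets meeting $A$, in the prescribed order. This is diffusion in a strong form. The model example is a product $f\times g$, where $f$ has a saddle with a transverse homoclinic point. If $g$ is integrable, no orbit of the product drifts at all. In this setting Arnold's expectation takes the following form.

\begin{question}\label{question}
For large $r$, is a $C^r$-typical a priori chaotic map transitive on its homoclinic class, whatever the dimension of $A$?
\end{question}

We answer yes under a pinching condition. The general statement is Theorem \ref{thm D} in Section \ref{sec main}. We first give a special case in which the condition is automatic.

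\subsection{Diffusion and scattering maps}

Since scattering maps can be shadowed by true orbits, one is led to look for sets invariant under several of them at once, and to destroy these sets by perturbation. The following results are the closest to ours.

\begin{itemize}
\item When $A$ is a surface, the boundary of an invariant domain can be studied by planar topology. This underlies the work of Moeckel \cite{Mo} and Le Calvez \cite{LC} on families of twist maps, and of Koropecki and Nassiri \cite{KN} on semigroups of area preserving maps. Gelfreich and Turaev \cite{GT} proved generic drift for real-analytic a priori chaotic maps with a two-dimensional twist cylinder.

\item In any dimension, Nassiri and Pujals \cite{NP} used symplectic blenders to construct open sets of maps with large transitive sets, accumulating on products $f\times g$ with $g$ integrable. Their construction does not give density.

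\item For perturbations of size $\epsilon$ of a system with integrable inner dynamics, diffusion in high dimension was obtained by Treschev \cite{Tr}, by Delshams, de la Llave and Seara \cite{DLS2}, and by Gidea, de la Llave and Seara \cite{GLS}. These results expand in $\epsilon$, and hold below a threshold that depends on the perturbation.

\item In the $C^1$ topology, a generic symplectic diffeomorphism is transitive, by Arnaud, Bonatti and Crovisier \cite{ABC}. The perturbations used there are not small in higher regularity.
\end{itemize}

When $\dim A>2$, we know of no earlier result giving diffusion for a $C^r$-dense subset of a whole neighbourhood, with $r$ large.

\begin{thm}\label{thm A}
Let $F_0\in\Diff^\infty(W,\omega)$ have a normally hyperbolic manifold $A$ with a channel. Assume that $\dim E^u=1$, and that $\|Dg^n\|$ grows subexponentially as $n\to\pm\infty$. Then $F_0$ has a $C^1$-open neighbourhood in $\Diff^\infty(W,\omega)$ containing an open and dense set of maps $F$ that are transitive on $\cC(F,A_F)$.
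\end{thm}

Two features should be noted:
\begin{enumerate}
\item the dimension of $A$ is arbitrary, and only the growth of the derivative of the inner map is restricted;
\item the set of diffusing maps is open as well as dense, and the scattering maps of $F_0$ need not be close to the identity.
\end{enumerate}
We work with smooth maps and closed manifolds $A$, so our theorems do not contain the analytic result of \cite{GT}. They do not address Arnold's original problem for nearly integrable systems, where a channel is not given in advance.

\subsection{Applications}

Let $f$ be a smooth symplectic diffeomorphism of a closed surface $\Sigma$. Assume that $f$ has a hyperbolic fixed point $p$ with a transverse homoclinic point, and let $\Lambda>1$ be the modulus of the expanding eigenvalue at $p$.

\begin{thm}\label{thm B}
Let $8\le r\le\infty$. Let $g$ be a $C^r$ symplectic diffeomorphism of a closed connected manifold $M$ with $\|Dg^{\pm1}\|<\Lambda^{1/8}$ for some metric. In a $C^1$-open neighbourhood of $f\times g$, there is a $C^r$-open and dense set of $C^r$ symplectic maps that are transitive on the homoclinic class of the continuation of $\{p\}\times M$. Each of them has an orbit whose projection to $M$ is dense.
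\end{thm}

The hypothesis holds for any given $g$ once $f$ is replaced by a high iterate.

For the second application, let $h\in C^\infty(\R^d)$ and $g_h(\varphi,I)=(\varphi+\nabla h(I),I)$ on $\T^d\times\R^d$. Let $B\subset\operatorname{int}B'$ be closed balls in $\R^d$. We write $\Phi_H$ for the time-one map of a Hamiltonian $H$.

\begin{thm}\label{thm C}
There is a neighbourhood of $0$ in $C^\infty([0,1]\times\Sigma\times\T^d\times B')$ containing an open and dense set of Hamiltonians $H$ with the following property. For every nonempty open set $O\subset B$, the map $\Phi_H\circ(f\times g_h)$ has an orbit segment whose action $I$ starts in $O$ and ends outside $B$.
\end{thm}

\subsection{Idea of the proof}

The starting point is an idea of Leguil and Zhang \cite{LZ}, which they attribute in spirit to Avila. To obtain accessibility of partially hyperbolic maps, they perturb many holonomy loops independently. When the number of loops is large compared with the dimension, a degeneracy at one point is so unlikely that it can be excluded at all points at once, although the objects involved are only H\"older continuous. We apply this count to channels in Section \ref{sec random}.

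In \cite{LZ} the loops come in continuous families, and these produce open sets through a topological argument. Channels are isolated, so we need another mechanism. We compose three scattering maps to obtain a map close to the identity. To leading order, it is the Hamiltonian flow of the symplectic area of a small quadrilateral of stable and unstable leaves (Section \ref{sec loops}). If the $1$-jets of finitely many channels span a certain vector bundle, these maps move every point across every hypersurface. Hence no closed invariant set can be touched by a ball from outside (Section \ref{sec criterion}).

Several ingredients are borrowed. The touching argument is Bony's \cite{Bo}. The relation between scattering maps and action integrals is developed in \cite{DLS1}. Asymptotics along homoclinic orbits were used to obtain open conditions for mixing by Field, Melbourne and T\"or\"ok \cite{FMT}. Lemma \ref{lem lin} is a simple case of the non-stationary normal forms of \cite{GK}. The use of recurrence to pass from scattering maps to orbits follows \cite{GT,GLS}.

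\begin{convention}
Constants, including those in $O(\cdot)$, may depend on $F$ and on finitely many fixed channels. They do not depend on the number of iterates, or on the small quantities $\varepsilon,\delta,\rho$. Derivatives are measured in fixed finite atlases.
\end{convention}

\section{Main result}\label{sec main}

Put $\lambda_-=\min\lambda$, $\lambda_+=\max\lambda$, and
\[
\theta=\max_A\frac{\mu}{\lambda},\qquad \nu=\frac{\lambda_-}{\lambda_+}.
\]

\begin{defi}[Pinching]
For an integer $k\ge8$, we say that $A$ is \emph{$k$-pinched} if the data in Definition \ref{def nh} can be chosen so that
\begin{equation}\label{pinch}
k\chi<\lambda_-,\qquad 2(\theta-1)+\frac5{k-2}<\nu.
\end{equation}
\end{defi}

For constant rates, this holds for some $k$ as soon as $\mu<\frac32\lambda$ and $\chi$ is small. The \emph{scattering group} of $F$ is the group generated by the scattering maps of all its channels.

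\begin{thm}\label{thm D}
Let $8\le k\le r\le\infty$, with $k$ finite. Let $F_0\in\Diff^r(W,\omega)$ have a $k$-pinched normally hyperbolic manifold $A$ with a channel. There are a $C^1$-open neighbourhood $\cU$ of $F_0$ in $\Diff^r(W,\omega)$ and a $C^k$-open subset $\cU_0\subset\cU$ such that:
\begin{enumerate}
\item for each $F\in\cU$ there is a finite-dimensional space of smooth autonomous Hamiltonians in which almost every small $H$ satisfies $F\circ\Phi_H\in\cU_0$; in particular, $\cU_0$ is $C^r$-dense in $\cU$;
\item for $F\in\cU_0$, every orbit of the scattering group is dense in $A_F$;
\item for $F\in\cU_0$, some forward orbit is dense in $\cC(F,A_F)$.
\end{enumerate}
\end{thm}

\section{Preliminaries}

\subsection{Invariant manifolds}\label{sub inv}

We use \cite[Theorem 4.1]{HPS}. If $F$ is $C^k$ and $k\chi<\lambda_-$, then $A$, $W^s(A)$ and $W^u(A)$ are $C^k$. These manifolds and the strong leaves persist under $C^1$-small perturbations. On compact parts, they vary continuously in the $C^1$ topology, and in the $C^k$ topology when $F$ does.

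Let $v$ be tangent to a strong stable leaf, and $v'$ tangent to $W^s(A)$ at the same point. Then
\[
\omega(v,v')=\omega(DF^nv,DF^nv')=O(e^{(\chi-\lambda_-)n}),
\]
so $\omega(v,v')=0$. The same holds on $W^u(A)$. Counting dimensions gives $\dim E^s=\dim E^u$ and
\begin{equation}\label{coiso}
TW^{ss}=(TW^s(A))^\omega,\qquad TW^{uu}=(TW^u(A))^\omega .
\end{equation}
Thus $W^s(A)$ and $W^u(A)$ are coisotropic, and the strong leaves are their characteristic leaves. We record some consequences.
\begin{itemize}
\item The bundles $E^s,E^u$, the strong foliations and the maps $\pi^s,\pi^u$ are $C^{k-1}$.
\item The manifold $A$ is symplectic, and $\omega$ pairs $E^s$ with $E^u$ nondegenerately.
\item Holonomy along characteristic leaves preserves $\omega$. So the scattering maps, like $g$, preserve the symplectic volume of $A$.
\item At a transverse homoclinic point, $W^{ss}$ is also transverse to $W^u(A)$. Near such a point, the local sheets of $W^s(A)$ and $W^u(A)$ meet in a manifold on which $\pi^s$ and $\pi^u$ are local diffeomorphisms. As channels are connected, two channels are equal or disjoint.
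\end{itemize}

Pinching is a $C^1$-open condition. So is the existence of a channel: a channel continues to a compact transverse intersection, on which $\pi^s$ and $\pi^u$ are local diffeomorphisms homotopic to diffeomorphisms.

Send a point $z\in W^{ss}(y)$ close to $y$ to the $E^s$-component of $\exp_y^{-1}z$. This identifies a neighbourhood $V_0$ of $A$ in $W^s(A)$ with a disc bundle in $E^s$, by a $C^{k-1}$ map. Define $U_0\subset W^u(A)$ in the same way, with $E^u$. We take these sets so small that $U_0\cap V_0=A$, and that the nonlinear fibre maps of $F$ on $V_0$ and of $F^{-1}$ on $U_0$ obey the bounds given by \eqref{rates}, with a uniform margin.

\subsection{Inclination and interpolation}

The following are standard forms of the inclination lemma. For the first, see the graph transform in \cite[\S\S3--4]{HPS}. For the second, see \cite{CW,Sa}.

\begin{lemma}\label{lem incl}
\begin{enumerate}
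\item Let $\Gamma$ be a channel. For large $n$, there is a piece $U_n$ of $W^u(A)$ containing $F^n\Gamma$ which is a graph over $U_0$, in a fixed tubular neighbourhood. It is disjoint from $U_0$, its $C^0$ norm is $O(e^{-\lambda_-n})$, and its $C^k$ norm is bounded. Symmetrically, there are pieces $V_n\supset F^{-n}\Gamma$ of $W^s(A)$ which are graphs over $V_0$ with the same properties.
\item Let $D$ be a disc of dimension $\dim E^u$, transverse to $W^s(A)$ at a point of $W^{ss}(y)$. If $n_i\to+\infty$ and $g^{n_i}y\to y'$, then every compact disc in $W^{uu}(y')$ is a $C^1$ limit of subdiscs of $F^{n_i}D$.
\end{enumerate}
\end{lemma}

In (1), one iterates a small neighbourhood in $W^u(A)$ of a forward iterate of $\Gamma$. This neighbourhood misses $U_0$, and $F^{-1}U_0\subset U_0$, so its iterates miss $U_0$ too. Up to terms involving lower derivatives, the graph transform multiplies the $j$-th derivative by a factor smaller than $e^{-\lambda_-+j\chi}$. This factor is less than $1$ for $j\le k$, whence the $C^k$ bound.

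We will also use the interpolation inequality on a ball of radius $\rho$,
\begin{equation}\label{interp}
\sup|D\phi|\le C\big(\rho^{-1}\sup|\phi|+\rho^{\ell-1}\sup|D^\ell\phi|\big).
\end{equation}
With $\ell=k$ and $\rho=e^{-\lambda_-n/k}$, it shows that $U_n$ and $V_n$ have $C^1$ norm $O(e^{-(1-1/k)\lambda_-n})$.

\section*{Standing hypotheses}

In Sections \ref{sec loops}--\ref{sec random}, $F\in\Diff^r(W,\omega)$ has a $k$-pinched normally hyperbolic manifold $A$ with a channel, and $8\le k\le r$.

\section{Holonomy around small loops}\label{sec loops}

Let $U=U_m$ and $V=V_n$ be given by Lemma \ref{lem incl}(1), for two channels that may be different. Let $\varepsilon$ be an upper bound for their $C^1$ norms, and assume that it is small. The intersections
\[
P=U\cap V_0,\qquad Q=U_0\cap V,\qquad R=U\cap V
\]
are graphs over $A$, with $C^1$ norm $O(\varepsilon)$ and bounded $C^k$ norm. The first two are iterates of the given channels. We regard $P$ as a section $a$ of $E^s$, and $Q$ as a section $b$ of $E^u$.

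Sliding along the local characteristic leaves of $U_0$, $V$, $U$ and $V_0$, in this order, gives diffeomorphisms
\[
A\xrightarrow{h_1}Q\xrightarrow{h_2}R\xrightarrow{h_3}P\xrightarrow{h_4}A .
\]
They move points by $O(\varepsilon)$. By \eqref{coiso}, the four foliations have bounded $C^{k-1}$ norm, and hence so do the maps $h_i$. Set $L=h_4h_3h_2h_1$.

\begin{lemma}\label{lem group}
The manifold $R$ is a channel, and $L=S_P\,S_R^{-1}S_Q$.
\end{lemma}

\begin{proof}
The points of $R$ are transverse homoclinic points. The maps
\[
\pi^u|_R=\pi^u|_P\circ h_3,\qquad \pi^s|_R=\pi^s|_Q\circ h_2^{-1}
\]
are diffeomorphisms, so $R$ is a channel and
$S_R^{-1}=\pi^u|_P\circ h_3h_2\circ(\pi^s|_Q)^{-1}$.
Also $S_Q=\pi^s|_Q\circ h_1$ and $S_P=h_4\circ(\pi^u|_P)^{-1}$. Composing gives the formula.
\end{proof}

\begin{cor}\label{cor many}
There are infinitely many channels with pairwise disjoint $F$-orbits.
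\end{cor}

\begin{proof}
The channels $U_n\cap V_n$ miss $U_0\cup V_0$ and come arbitrarily close to $A$. In the orbit of any channel, all but finitely many members lie in $U_0\cup V_0$, and each member is at positive distance from $A$. So the channels $U_n\cap V_n$ do not lie in finitely many orbits. Distinct channels are disjoint, and the claim follows.
\end{proof}

The next lemma computes $L$ to leading order. In a $C^k$ chart of $A$, write $v(y)=L(y)-y$, and put $\sigma(y)=|a(y)|+|b(y)|$.

\begin{lemma}\label{lem area}
On each sufficiently small chart there is a function $\cA$, with bounded derivatives of orders $1,\dots,k-1$, such that for every unit vector $w$,
\begin{align}
v(y)&=O(\varepsilon\,\sigma(y)),\label{est v}\\
\cA(y)&=-\omega(a(y),b(y))+O(\varepsilon\,\sigma(y)^2),\label{est A}\\
d\cA_y(w)&=-\omega_y(w,v(y))+O\big((|v(y)|+\|Dv(y)\|)\,|v(y)|\big).\label{est dA}
\end{align}
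\end{lemma}

\begin{proof}
Work in a Darboux chart of $W$, and let $\vartheta$ be a primitive of $\omega$ there. The local leaves are graphs over fixed linear subspaces, with bounded $C^2$ norm. Join the successive points
\[
y,\quad h_1y,\quad h_2h_1y,\quad h_3h_2h_1y,\quad Ly
\]
by the lifts of straight segments to the corresponding leaves. Then return from $Ly$ to $y$ by a straight segment in the chart of $A$. Let $\cA(y)$ be the integral of $\vartheta$ along this closed curve.

Let $q_1,\dots,q_4$ be the chords of the first four sides, and let $s=\sum|q_i|$, so that $s=O(\varepsilon)$. Along the first and third sides, the leaves make an angle $O(\varepsilon)$ with $E^u(y)$. Along the second and fourth, they make an angle $O(\varepsilon)$ with $E^s(y)$. Therefore
\[
q_1,q_3\in E^u(y)+O(\varepsilon s),\qquad q_2,q_4\in E^s(y)+O(\varepsilon s).
\]
Their sum $Ly-y$ lies in $T_yA+O(s^2)$. Comparing components in $E^s\oplus TA\oplus E^u$, we find that $q_1+q_3$, $q_2+q_4$ and $Ly-y$ are all $O(\varepsilon s)$. Moreover,
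\[
q_1=b(y)+O(s^2),\qquad q_4=-a(Ly)+O(s^2)=-a(y)+O(\varepsilon s).
\]
It follows that $s=O(\sigma(y))$, which proves \eqref{est v}.

The vertices of the curve are thus within $O(\varepsilon\sigma(y))$ of those of the parallelogram spanned by $b(y)$ and $a(y)$. Replacing each side by its chord changes the integral by $O(s^3)$. The parallelogram has area $\omega(b(y),a(y))$, and \eqref{est A} follows.

Now move $y$ in the direction $w$. By Stokes' theorem, $d\cA_y(w)$ is the integral along the curve of $\omega$, evaluated on the variation field and the tangent vector. On each of the first four sides, the variation is tangent to one of $U_0,V,U,V_0$, and the tangent vector is characteristic for that manifold. These sides contribute zero. The last side gives, in the chart of $A$,
\[
d\cA_y(w)=-\int_0^1\omega_{y+t v(y)}\big(w+t\,Dv(y)w,\ v(y)\big)\,dt .
\]
This proves \eqref{est dA}. It also bounds the $C^{k-2}$ norm of $d\cA$.
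\end{proof}

\section{A stable criterion for minimality}\label{sec criterion}

\subsection{Linearized jets}

Let $J\to A$ be the vector bundle of $1$-jets of sections of $E^u$. The map $F^{-1}$ acts on the sections of $\pi^u$. In the coordinates on $U_0$, this gives a fibre-preserving $C^{k-2}$ map $\widehat T$, defined near the zero section of $J$, which covers $g^{-1}$ and preserves the zero section. Its fibre derivative along the zero section is the linear map $T$ induced on jets by $DF^{-1}|_{E^u}$.

The bundle $J$ is an extension of $E^u$ by $\operatorname{Hom}(TA,E^u)$. The map $T$ is triangular, with diagonal blocks $DF^{-1}$ and $\xi\mapsto DF^{-1}\circ\xi\circ Dg$. Giving the second block a small weight, we obtain a norm on $J$ for which $T\colon J_{gy}\to J_y$ satisfies
\begin{equation}\label{Tnorm}
\|T\|<e^{-\lambda(y)+\chi},\qquad \|T^{-1}\|<e^{\mu(y)+\chi}.
\end{equation}
By \eqref{pinch}, we have $\theta<3/2$ and $3\chi<3\lambda/8$. Hence $\mu+3\chi<2\lambda$, and $\widehat T$ can be linearized.

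\begin{lemma}\label{lem lin}
On a small disc bundle $D\subset J$, the maps $T^{-n}\widehat T^n$ converge uniformly to a map $\Theta$ covering the identity of $A$. It satisfies
\[
\Theta\circ\widehat T=T\circ\Theta,\qquad \Theta(\xi)=\xi+O(|\xi|^2).
\]
The map $\Theta$ is $\alpha$-H\"older on $D$ for some $\alpha\in(0,1]$. It is $C^1$ along the fibres, and its fibre derivative is continuous on $D$ and invertible. The convergence is locally uniform with respect to $F$ in the $C^k$ topology.
\end{lemma}

The proof is given in Appendix \ref{app}.

Let $\Gamma$ be a channel, and let $b_n$ be the section of $E^u$ representing $F^{-n}\Gamma$. By Lemma \ref{lem incl}, the jets of $b_n$ lie in $D$ for large $n$. We define a continuous section of $J$ by
\begin{equation}\label{def x}
x_\Gamma(y)=T^{-n}\,\Theta\big(j^1b_n(g^{-n}y)\big).
\end{equation}
By Lemma \ref{lem lin}, this does not depend on the large integer $n$.

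\begin{defi}[Nondegeneracy]
We say that $F$ is \emph{nondegenerate} if it has channels $\Gamma_1,\dots,\Gamma_N$ such that $x_{\Gamma_1}(y),\dots,x_{\Gamma_N}(y)$ span $J_y$ for every $y\in A$.
\end{defi}

\begin{lemma}\label{lem open}
Nondegeneracy is a $C^k$-open condition.
\end{lemma}

\begin{proof}
By Subsection \ref{sub inv}, the invariant manifolds and the channels vary continuously with $F$ in the $C^k$ topology. Identify the bundles $J$ of nearby maps by isomorphisms close to the identity. Then $T$, $\widehat T$ and each $j^1b_n$ vary continuously. By Lemma \ref{lem lin}, so does $\Theta$, and hence so does $x_\Gamma$. Spanning over the compact base $A$ is an open condition.
\end{proof}

\subsection{The criterion}

\begin{prop}\label{prop minimal}
If $F$ is nondegenerate, then every orbit of its scattering group is dense in $A$.
\end{prop}

\begin{proof}
Suppose that a closed set $Z$, different from $\emptyset$ and $A$, is invariant under the scattering group. Since $A$ is connected, $Z$ has a boundary point. In a chart around it, take a nearby point $y_0\notin Z$ and a point $y\in Z$ closest to $y_0$. The function
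\[
\phi(z)=|y-y_0|^2-|z-y_0|^2
\]
is nonpositive on $Z$ near $y$, vanishes at $y$, and has $d\phi_y\neq0$. Let $w\ne0$ be the vector with $d\phi_y=\omega_y(w,\cdot)$. We will estimate a derivative in the direction $w$ from above and from below, and reach a contradiction.

\medskip
\emph{Choice of the loops.} For small $\delta>0$, let $m,n$ be the least integers such that
\[
\sum_{i=1}^{m}\lambda(g^{-i}y)\ge\log\frac1\delta,\qquad
\sum_{i=0}^{n-1}\lambda(g^{i}y)\ge\log\frac1\delta .
\]
Then $e^{-\lambda_-m}$ and $e^{-\lambda_-n}$ are at most $\delta^\nu$, while $e^{\chi m}$ and $e^{\chi n}$ are $O(\delta^{-1/k})$.

For each $j\le N$, apply Section \ref{sec loops} with $P=F^m\Gamma_1$ and $Q=F^{-n}\Gamma_j$. The section $a$ is the same for all $j$. We now write $b^j$ for the section representing $Q$. By the remark after \eqref{interp}, we may take $\varepsilon=C\delta^{\nu-1/k}$. Put
\[
\rho=\delta^{3/(k-2)},\qquad E=\varepsilon\delta^2/\rho .
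\]
By \eqref{pinch}, $\nu>5/(k-2)$, so $\varepsilon=o(\rho)$. Also $\rho^{k-2}=\delta^3=O(E)$.

\medskip
\emph{Upper bound.} If $y'\in B(y,\rho)$ and $-m\le i\le n$, then
\[
d(g^iy',g^iy)=O(\rho\delta^{-1/k})=o(1).
\]
The fibre maps on $V_0$ and $U_0$ obey \eqref{rates} with a uniform margin, and $\lambda$ is uniformly continuous. Hence $\sigma=O(\delta)$ on $B(y,\rho)$.

Apply \eqref{interp} on this ball, with $\ell=k-1$, to $v$ and to $\cA+\omega(a,b^j)$. By \eqref{est v} and \eqref{est A},
\[
v=O(\varepsilon\delta),\qquad Dv=O(\varepsilon\delta/\rho),\qquad
d\big(\cA+\omega(a,b^j)\big)=O(E).
\]
In particular, $(\sup|v|)^2$ and $\sup\|Dv\|\cdot\sup|v|$ are $O(E)$. So \eqref{est dA} gives
\begin{equation}\label{leading}
\omega_y(w,v(y))=\partial_w\big[\omega(a,b^j)\big](y)+O(E).
\end{equation}
Since $L$ moves points by $O(\varepsilon)=o(\rho)$, the point $L^{-1}y$ lies in $B(y,\rho)$, and
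\[
L^{-1}y-y=-v(L^{-1}y)=-v(y)+O(E).
\]
By Lemma \ref{lem group}, both $Ly$ and $L^{-1}y$ belong to $Z$. Therefore
\[
0\ge\phi(L^{\pm1}y)=\pm\,\omega_y(w,v(y))+O(E).
\]
Together with \eqref{leading}, this shows that
\begin{equation}\label{upper}
\max_j\big|\partial_w[\omega(a,b^j)](y)\big|=O\big(\delta^{\,2+\nu-\frac1k-\frac3{k-2}}\big).
\end{equation}

\medskip
\emph{Lower bound.} The formula $\zeta(j^1b(y))=\partial_w[\omega(a,b)](y)$ defines a linear functional $\zeta$ on $J_y$. On the subspace $\operatorname{Hom}(T_yA,E^u(y))$ it is $\xi\mapsto\omega(a(y),\xi(w))$. Hence $\|\zeta\|\ge c|a(y)|$ for some $c>0$. Since $\Gamma_1$ misses $A$ and $\mu\le\theta\lambda$, the bounds \eqref{rates} give $|a(y)|\ge c\delta^\theta$, after decreasing $c$.

By \eqref{Tnorm}, we have $|j^1b^j(y)|=O(\delta^{1-1/k})$, and the inverse of $T^n\colon J_{g^ny}\to J_y$ has norm $O(\delta^{-\theta-1/k})$. Lemma \ref{lem lin} and \eqref{def x} give
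\[
j^1b^j(y)=T^nx_{\Gamma_j}(g^ny)+O(\delta^{2-2/k}).
\]
By nondegeneracy and compactness, every functional $\zeta'$ on a fibre of $J$ satisfies $\max_j|\zeta'(x_{\Gamma_j})|\ge c\|\zeta'\|$. Take $\zeta'=\zeta\circ T^n$. Since $\theta+3/k<2$, we obtain, for small $\delta$,
\begin{equation}\label{lower}
\max_j|\zeta(j^1b^j(y))|\ge\|\zeta\|\big(c'\delta^{\theta+1/k}-C\delta^{2-2/k}\big)\ge c''\delta^{2\theta+1/k},
\end{equation}
with $c',c''>0$.

The left sides of \eqref{upper} and \eqref{lower} are equal. But \eqref{pinch} implies
\[
2\theta+\frac1k<2+\nu-\frac1k-\frac3{k-2}.
\]
Letting $\delta\to0$ gives a contradiction.
\end{proof}

\section{Independent perturbations of many channels}\label{sec random}

We now show that degeneracy can be removed at all points simultaneously. The final count is adapted from the parameter exclusion of \cite{LZ}.

\begin{prop}\label{prop dense}
There is a finite-dimensional space of smooth Hamiltonians in which almost every small $H$ makes $F\circ\Phi_H$ nondegenerate.
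\end{prop}

\begin{proof}
Let $\alpha$ be the exponent in Lemma \ref{lem lin}, and let $d_*$ be the dimension of the total space of the unit sphere bundle of $J^*$. Fix an integer $N>d_*/\alpha$. By Corollary \ref{cor many}, there are channels $\Gamma_1,\dots,\Gamma_N$ with disjoint orbits.

\medskip
\emph{Supports.} The iterates of a channel converge to $A$ in both time directions, so they are pairwise distinct, and hence disjoint. We can therefore choose neighbourhoods $O_j$ of $\Gamma_j$ in $W$ with disjoint closures, which avoid $A$ and all the other iterates of the $N$ channels. Next choose neighbourhoods $U'_j\subset W^u(A)$ and $V'_j\subset W^s(A)$ of $\Gamma_j$ such that $F^{-i}U'_j$ and $F^iV'_j$ avoid $\bigcup_l\overline{O_l}$ for all $i\ge1$. This is possible because only finitely many values of $i$ need attention.

Let $H=\sum H_j$, with $H_j$ small and supported in $O_j$, and put $F_H=F\circ\Phi_H$. The map $F_H$ equals $F$ near $A$. So it has the same $A$, $J$ and $T$, and the same $\Theta$ near the zero section. Points of $U'_j$ keep their backward orbits. Thus $U'_j$ lies in the unstable manifold of $F_H$, with the same projection $\pi^u$. Likewise, $\Phi_H^{-1}(V'_j)$ lies in the stable manifold of $F_H$. The continuation of $\Gamma_j$ is therefore
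\[
U'_j\cap\Phi_{H_j}^{-1}(V'_j),
\]
which depends on $H_j$ alone. Let $\gamma_j^{H_j}$ be the corresponding section of $\pi^u$. By \eqref{def x}, its linearized jet is obtained from $j^1\gamma_j^{H_j}$ by a map that does not depend on $H$. This map is $\alpha$-H\"older. Its fibre derivative is continuous and invertible.

\medskip
\emph{Moving one channel.} Fix $j$, and let $\dot\gamma$ be the derivative of $\gamma_j^{tH_j}$ at $t=0$. It is tangent to the strong unstable leaves. Differentiating the relation $\Phi_{tH_j}\circ\gamma_j^{tH_j}\in V'_j$ shows that $\dot\gamma+X_{H_j}$ is tangent to $V'_j$. We use the convention $\omega(X_H,\cdot)=dH$. By \eqref{coiso},
\[
\omega(\dot\gamma,s)=-dH_j(s)\qquad\text{for all } s\in TW^{ss}|_{\Gamma_j}.
\]
By transversality, $\omega$ pairs $TW^{uu}$ and $TW^{ss}$ nondegenerately along $\Gamma_j$. So this equation determines $\dot\gamma$ from the restriction of $dH_j$ to $TW^{ss}|_{\Gamma_j}$.

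That restriction can be any $C^2$ section of the dual bundle. Indeed, $TW^{ss}$ meets $T\Gamma_j$ trivially, so we may take $H_j$ linear on the fibres of a tubular neighbourhood of $\Gamma_j$, and cut it off. By compactness, finitely many such functions give variations $\dot\gamma$ whose $1$-jets span at every point. This remains true after a $C^2$-small approximation of the functions. We may thus take them smooth and supported in $O_j$.

Let $t_j$ range over their linear span, and write $x_j(y,t_j)\in J_y$ for the linearized jet of the perturbed channel. For $t_j$ in a small ball $B_j$, we have shown that:
\begin{enumerate}
\item[(i)] $x_j$ is $\alpha$-H\"older in $y$, uniformly in $t_j$;
\item[(ii)] $\partial_{t_j}x_j$ is continuous in $(y,t_j)$, and is onto $J_y$ at $t_j=0$.
\end{enumerate}
By (ii) and compactness, after shrinking $B_j$ there is $c>0$ with the following property. For each $y$ and each unit functional $\zeta\in J_y^*$, the function $\zeta(x_j(y,\cdot))$ has derivative at least $c$ throughout $B_j$ in some fixed unit direction. Integrating along the lines in that direction gives
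\begin{equation}\label{sublevel}
\operatorname{Leb}\{t_j\in B_j:\ |\zeta(x_j(y,t_j))|\le\eta\}=O(\eta),
\end{equation}
uniformly in $(y,\zeta)$.

\medskip
\emph{The count.} Call $t=(t_j)\in\prod B_j$ \emph{bad} if the vectors $x_j(y,t_j)$ fail to span $J_y$ for some $y$. In that case some unit functional on $J_y$ vanishes on all of them. Choose a $\rho$-dense subset of the unit sphere bundle of $J^*$ with $O(\rho^{-d_*})$ elements. By (i), for each bad $t$ this subset has an element $(y,\zeta)$ such that
\[
|\zeta(x_j(y,t_j))|\le C\rho^\alpha\qquad\text{for all } j=1,\dots,N.
\]
For fixed $(y,\zeta)$, these $N$ conditions concern different variables. By \eqref{sublevel}, they define a set of measure $O(\rho^{N\alpha})$. The bad set therefore has measure $O(\rho^{N\alpha-d_*})$ for every small $\rho$. Since $N\alpha>d_*$, it has measure zero.
\end{proof}

\section{The proof of the theorems}

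\begin{proof}[Proof of Theorem \ref{thm D}]
Let $\cU$ be a $C^1$-open neighbourhood of $F_0$ in which the continuation of $A$ is $k$-pinched and has a channel. Let $\cU_0$ be the set of nondegenerate maps in $\cU$. It is $C^k$-open by Lemma \ref{lem open}. Assertions (1) and (2) are Propositions \ref{prop dense} and \ref{prop minimal}.

To prove (3), fix $F\in\cU_0$, write $A$ for $A_F$, and let $\cT$ be the set of transverse homoclinic points. Let $O\subset W$ be an open set meeting $\cT$, and put
\[
\cT_O=\cT\cap\bigcup_{n\ge0}F^n(O),\qquad Y=\pi^s(\cT_O).
\]
The set $Y$ is nonempty, and it is open in $A$ by Subsection \ref{sub inv}. We claim:
\begin{itemize}
\item[$(*)$] if $y\in Y$ is forward recurrent for $g$, then every $z'\in\cT\cap W^{uu}(y)$ is a limit of points of $\cT_O$, in the topology of $W^s(A)$.
\end{itemize}
Indeed, take $z\in\cT\cap F^{n_0}(O)$ with $\pi^s(z)=y$. Let $D\subset F^{n_0}(O)$ be a small disc around $z$ in its strong unstable leaf. By Lemma \ref{lem incl}(2), along the return times of $y$, the iterates of $D$ contain discs converging in $C^1$ to a neighbourhood of $z'$ in $W^{uu}(y)$. These discs cross the local sheet of $W^s(A)$ at $z'$ transversally, at points of $\cT_O$. This proves $(*)$.

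Let $S$ be the scattering map of a channel. By Poincar\'e recurrence, the $g$-recurrent points are dense in $Y$. So $(*)$ gives $S(\overline Y)\subset\overline Y$. The $S$-recurrent points are also dense in $Y$. If $y\in Y$ and $S^{n_i}y\to y$ with $n_i\ge1$, then
\[
S^{-1}y=\lim S^{n_i-1}y\in\overline Y.
\]
Thus $\overline Y$ is invariant under the scattering group. By (2), $Y$ is dense in $A$.

Let $O'$ be another open set meeting $\cT$. The set $\pi^u(O'\cap\cT)$ is open and nonempty, so it contains a $g$-recurrent point of $Y$. By $(*)$, $O'$ meets $\cT_O$. In other words, a point of $O\cap\cT$ has a forward iterate in $O'$. Since $\cT$ is dense in the compact set $\cC(F,A)$, Baire's theorem gives a dense forward orbit.
\end{proof}

The set $\cC(F,A)$ has no isolated points, because $\dim A>0$. So a dense forward orbit returns infinitely often to each open set meeting it. This justifies the statement on prescribed itineraries made in the introduction.

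\begin{proof}[Proof of Theorem \ref{thm A}]
Choose a metric on the line bundle $E^u$ in which $DF_0$ expands by $e^{\tau(y)}$, with $\tau>0$. Give $E^s$ the dual metric with respect to $\omega$. Then $DF_0$ contracts $E^s$ by $e^{-\tau(y)}$. Put $\lambda=(1-\eta)\tau$ and $\mu=(1+\eta)\tau$. The number $\nu$ does not depend on $\eta$, so the second inequality of \eqref{pinch} holds for small $\eta$ and large $k$.

Now take $0<\chi'<\chi<\lambda_-/k$. By subexponential growth, the series
\[
\sum_{n\in\mathbb Z}e^{-2\chi'|n|}\|Dg^nv\|^2
\]
defines a continuous metric on $TA$, in which $\|Dg^{\pm1}\|\le e^{\chi'}$. The strict inequalities survive a smooth approximation of the metric. Hence $A$ is $k$-pinched, and Theorem \ref{thm D} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm B}]
If $q$ is a transverse homoclinic point of $p$, then $\{q\}\times M$ is a channel for $A=\{p\}\times M$. Take constants $\lambda<\log\Lambda<\mu$ close to $\log\Lambda$. Then $\nu=1$ and $\theta$ is close to $1$, so $A$ is $8$-pinched and Theorem \ref{thm D} applies. The continuation of $A$ projects onto $M$, and the last assertion follows.
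\end{proof}

\begin{proof}[Proof of Theorem \ref{thm C}]
Embed $B'$ in a large torus $\R^d/K\mathbb Z^d$, and extend $h|_{B'}$ to a smooth function $\tilde h$ on that torus. Let $M=\T^d\times(\R^d/K\mathbb Z^d)$ and $F_0=f\times g_{\tilde h}$. The derivatives of the iterates of $g_{\tilde h}$ grow at most linearly. So Theorem \ref{thm D} applies to $F_0$, as in the proof of Theorem \ref{thm A}.

Let $\mathcal N$ be a small open neighbourhood of $0$ in $C^\infty([0,1]\times\Sigma\times M)$. The set $\mathcal N_0$ of $H\in\mathcal N$ with $\Phi_H\circ F_0\in\cU_0$ is open. It is also dense, by Theorem \ref{thm D}(1). Indeed, if $G$ is a small autonomous Hamiltonian, then
\[
\Phi_H\circ F_0\circ\Phi_G=\Phi_{H'}\circ F_0,\qquad H'_t=H_t+G\circ F_0^{-1}\circ(\Phi_H^t)^{-1},
\]
and $H'$ is close to $H$.

Restriction to the actions in $B'$ is a continuous linear surjection of Fr\'echet spaces, and hence an open map. So the image of $\mathcal N_0$ is open and dense in the image of $\mathcal N$, which is a neighbourhood of $0$. For $H\in\mathcal N_0$, the map $\Phi_H\circ F_0$ has a forward orbit whose projection to $M$ is dense and recurrent. Its action enters $O$ and later leaves $B$. If $\mathcal N$ is small, the segment from this entry to the first exit from $B$ depends only on the restrictions of $H$ and $\tilde h$ to the actions in $B'$. It is therefore an orbit segment of the original map.
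\end{proof}

\appendix
\section{}\label{app}

\begin{proof}[Proof of Lemma \ref{lem lin}]
Since $\mu+3\chi<2\lambda$, we have
\[
q=\max_A e^{\mu+3\chi-2\lambda}<1.
\]
By \eqref{Tnorm}, on a small disc bundle $D$ the fibre derivative of $\widehat T$, from the fibre over $gy$ to the fibre over $y$, has norm at most $e^{-\lambda(y)+\chi}<1$. In particular, $\widehat T(D)\subset D$. As $\widehat T$ is $C^2$, the remainder $\widehat T-T$ is $O(|\xi|^2)$, and its fibre derivative is $O(|\xi|)$.

Put $\Theta_n=T^{-n}\widehat T^n$. Then
\[
\Theta_{n+1}-\Theta_n=T^{-(n+1)}\circ(\widehat T-T)\circ\widehat T^n .
\]
In this expression, and in its fibre derivative, each of the first $n$ steps contributes one factor at most $e^{\mu+\chi}$ and two factors at most $e^{-\lambda+\chi}$, all evaluated at the same point of $A$. Hence the difference is $O(q^n|\xi|^2)$, and its fibre derivative is $O(q^n|\xi|)$.

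So $\Theta_n$ converges uniformly, together with its fibre derivative, to a map $\Theta$. We have $\Theta(\xi)=\xi+O(|\xi|^2)$, and the fibre derivative of $\Theta$ is $\mathrm{Id}+O(|\xi|)$. It is invertible after shrinking $D$. The relation $\Theta_n\circ\widehat T=T\circ\Theta_{n+1}$ gives $\Theta\circ\widehat T=T\circ\Theta$. All these constants are locally uniform in $F$ in the $C^k$ topology.

Finally, $\Theta_n$ is a composition of $2n$ maps, each equal to $\widehat T$ or $T^{-1}$. The intermediate points are of the form $\widehat T^i\xi$ or $\Theta_i(\widehat T^{n-i}\xi)$, so they stay in a bounded subset of $J$. Hence $\Theta_n$ has Lipschitz constant $O(K^n)$ on $D$, for some $K>1$. For all $n$,
\[
d(\Theta\xi,\Theta\xi')=O\big(q^n+K^nd(\xi,\xi')\big).
\]
Choose $n$ so that the two terms are comparable. This gives the H\"older estimate, with $\alpha=\log(1/q)/\log(K/q)$.
\end{proof}

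\end{document}
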